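\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[american]{babel}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\gr}{grad}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fr}{\mathfrak{r}}

\begin{document}

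\title[Division rings without free subgroups]{Division rings with valuation and without free subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a countable field of characteristic zero. We construct a noncommutative
division ring with center $k$ in which any two elements satisfy a nontrivial semigroup
relation. This disproves Lichtman's conjecture on free subgroups of division rings and
Klein's conjecture on free subsemigroups of domains. The division ring has a discrete
valuation with commutative graded ring, and it can be ordered whenever $k$ can.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Noncommutative division rings have long been expected to contain free objects. The oldest
form of this expectation is due to A.~I.~Lichtman \cite{Lichtman77} and dates from 1977:
\begin{enumerate}
\item[(G)] The multiplicative group of every noncommutative division ring has a free
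subgroup of rank two.
\end{enumerate}
It was proved for division rings of finite dimension over the center \cite{Goncalves}, for
those with uncountable center \cite{Chiba}, for those with a nonabelian nilpotent-by-finite
subgroup \cite{Lichtman78}, and for the division rings of fractions of Ore extensions of
fields \cite{BellGoncalves}. It is recorded as open in \cite{ChuaHai}. A companion
conjecture was made by A.~A.~Klein \cite{Klein}:
\begin{enumerate}
\item[(S)] Every noncommutative domain has a free multiplicative subsemigroup of rank two.
\end{enumerate}
This one is known for uncountable centers \cite{MakarSemigroups}, \cite{Klein}, and for many
algebras over countable fields \cite{Letzter}.

There are also conjectures (A) and (GA), see \cite{MakarSubobjects}, \cite{Survey},
\cite{SanchezI}. They predict, respectively, a free algebra and a free group algebra in every
division ring that is finitely generated and infinite dimensional over its center. Both fail
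for the algebraic division ring recently constructed in \cite{OpenAI}. That result does not
decide (G) or (S), since algebraic elements may well generate free groups.

Valuations are one of the main sources of free objects. J.~S\'anchez \cite{SanchezI} showed
that, for a real valuation, homogeneous elements of positive degree that generate a free
algebra in the graded ring give rise to a free group algebra in the division ring. This
criterion is applied in \cite{BellGoncalves} and \cite{SanchezII}. It leaves untouched the
valuations with commutative graded ring, such as those produced by microlocalization of
enveloping algebras. The aim of this work is to show that all four conjectures fail in
precisely that setting.

\medskip

Our main result, proved as Theorem~\ref{theo:main}, is the following.

\begin{theorem*}
Let $k$ be a countable field of characteristic zero. There exists a noncommutative division
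ring $D$ with the following four properties.
\begin{enumerate}[\rm(1)]
\item For all $a,b\in D$ there are different semigroup words $p,q$ in two letters such that
$p(a,b)=q(a,b)$.
\item The center of $D$ is $k$, every element of $D\setminus k$ is transcendental over $k$,
and $D$ is generated by two elements as a division $k$-algebra.
\item There is a surjective valuation $\upsilon\colon D\rightarrow\mathbb{Z}\cup\{\infty\}$,
trivial on $k$, such that $\gr_\upsilon(D)$ is commutative.
\item Every ordering of $k$ extends to an ordering of $D$.
\end{enumerate}
In particular, $D$ contains no free group, no free semigroup and no free algebra of rank two.
\end{theorem*}

By \cite{Chiba}, the countability of $k$ is necessary. We do not settle the case of positive
characteristic.

The plan is to start from a free object, to invert more and more elements, and to impose one
relation on each pair of units that appears. Constructions of this kind are familiar for
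hyperbolic groups \cite{Olshanskii}, and \cite{OpenAI} also imposes countably many relations
one at a time, by quite different means. The difficulty is to prevent a collapse. We work with
formal deformations $A$ of commutative domains $A/\hbar A$, in which elements can always be
inverted by the method of Cohn \cite{Cohn}, see also \cite{AVV}. A group relation in $A$ has a
leading term in the Poisson algebra $A/\hbar A$, and the differential of that term has in turn a
leading term $r$ in a graded Lie algebra $L$. If $r$ is \emph{inert}, a notion that goes back to
\cite{Labute}, \cite{Anick}, \cite{HalperinLemaire}, then the relation merely eliminates some
variables of high degree and no collapse occurs.

This leads to a problem on Lie algebras. We need a class of graded Lie algebras in which
independent homogeneous elements never commute, and such that any two homogeneous elements of
different degrees can be made to satisfy an inert relation without leaving the class. The class
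that works consists of Lie algebras that degenerate to a semidirect product $P\ltimes\LL(M)$,
where $\LL(M)$ is the free Lie algebra on a $P$-module $M$. The key point is to require
$M\otimes M$, rather than $M$, to be torsion-free. This weaker condition survives a suitably
chosen relation.

\medskip

Section~\ref{sec:prelim} collects notation and standard tools. In Section~\ref{sec:admissible}
we introduce the class of Lie algebras just described, and in Section~\ref{sec:Lie} we prove
that relations can be imposed within it. Section~\ref{sec:deformations} transfers this result
to formal deformations. The division ring is assembled in Section~\ref{sec:division}.


\section{Preliminaries}\label{sec:prelim}

Throughout, $k$ is a countable field of characteristic zero and $\Omega$ is an algebraic
closure of $k(t_1,t_2,\dotsc)$. Thus $\Omega$ is countable. Until the end of
Section~\ref{sec:Lie}, the ground field is $\Omega$ unless we say otherwise. A field as a
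subscript denotes extension of scalars.

A \emph{graded} Lie algebra is a Lie algebra $L=\bigoplus_{n\geq1}L_n$ with
$[L_i,L_j]\subseteq L_{i+j}$ and all $L_n$ finite dimensional. It is \emph{multigraded} if this
grading is refined to a grading by $\mathbb{Z}\times\mathbb{Z}^s$. In that case
\emph{homogeneous} refers to the finer grading, and \emph{degree} to its first coordinate.
Modules over graded Lie algebras are graded right modules unless otherwise stated, and tensor
products carry the diagonal action. The enveloping algebra $U(L)$ acts on $L$ by
$a\cdot b=[a,b]$. For instance, $a\cdot b^2=[[a,b],b]$. A \emph{Lie monomial} is an iterated
bracket.

For a subalgebra $E$ of $L$ and an $E$-module $V$ we write $\Ind_E^LV=V\otimes_{U(E)}U(L)$.
For any $L$-module $V'$ there is the tensor identity
\begin{equation}\label{eq:tensor}
(\Ind_E^LV)\otimes V'\cong\Ind_E^L(V\otimes V').
\end{equation}
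In particular, $V'\otimes U(L)$ is free on the elements $y\otimes1$, where $y$ runs through any
basis of $V'$. We abbreviate Poincar\'e--Birkhoff--Witt as PBW.

Let $\LL(M)\subseteq T(M)$ be the free Lie algebra and the tensor algebra on a vector space
$M$. The elements of $M^{\otimes\ell}$ have \emph{length} $\ell$. We use three classical facts,
see \cite{Reutenauer}. Subalgebras of free Lie algebras are free. In a graded free Lie algebra
$N$, homogeneous elements whose classes form a basis of $N/[N,N]$ are free generators. Finally,
by the elimination theorem, the ideal generated by a subset $\Sigma$ of a set of free generators
is freely generated by the elements $a\cdot q$, where $a\in\Sigma$ and $q$ is a word in the
remaining generators.

Let $B$ be an ideal of a Lie algebra $N$ and let $Q=N/B$. Writing $U(N)_+$ for the augmentation
ideal, we set
$$X(N,B)=U(N)_+/U(N)_+B.$$
This is a $Q$-module under right multiplication. The natural map $d\colon N\rightarrow X(N,B)$
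satisfies $d[a,b]=da\cdot b-db\cdot a$, and its kernel is $[B,B]$. Its restriction to $B$ gives
the Magnus embedding of $Q$-modules $B/[B,B]\hookrightarrow X(N,B)$. If a Lie algebra $P$ acts
on $N$ by derivations preserving $B$, then $X(N,B)$ is a module over $P\ltimes Q$ and $d$ is
$P$-linear. If moreover $N=\LL(M)$ for a $P$-module $M$, then
\begin{equation}\label{eq:Xfree}
X(N,B)=M\otimes U(Q)=\Ind_P^{P\ltimes Q}M.
\end{equation}

\medskip

A module over a domain is \emph{torsion-free} if $mq=0$ implies $m=0$ or $q=0$. For a module
over a Lie algebra, the domain is the enveloping algebra. This property passes to submodules,
extensions and ascending unions. Observe that if $V\otimes V$ is a torsion-free $P$-module,
then every nonzero $b\in P$ acts injectively on $V$, because $mb=0$ implies $(m\otimes m)b=0$.

\begin{lem}\label{lem:tf}
Let $P$ be a graded Lie algebra over any field and let $V$ be a torsion-free $P$-module. The
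following hold.
\begin{enumerate}[\rm(1)]
\item $V\otimes V'$ is torsion-free for every $P$-module $V'$.
\item $\Ind_P^{P\ltimes Q}V$ is torsion-free for every graded Lie algebra $P\ltimes Q$.
\item If the field is algebraically closed, then $V$ remains torsion-free after any extension
of scalars.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Grade $V\otimes V'$ by the degree of the second factor. If $\sum m_i\otimes y_i$ is the
lowest component of $m\neq0$, with the $y_i$ linearly independent, then the lowest component of
$mq$ is $\sum m_iq\otimes y_i$, which is nonzero for $q\neq0$.

(2) Identify the module with $V\otimes U(Q)$ and the enveloping algebra with
$U(P)\otimes U(Q)$. The action of $P$ on $Q$ raises degrees. Taking lowest components in the
second factor, we may therefore assume that this action is trivial. Using the PBW filtration we
may then replace $U(Q)$ by a polynomial ring. Now compare leading monomials.

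(3) An equality $mq=0$ with $m,q\neq0$ over an extension has its coefficients in a finitely
generated algebra. By the Nullstellensatz it specializes to such an equality over the ground
field.
\end{proof}

A \emph{filtration} of a graded Lie algebra $L$ is a descending family of graded subspaces
$L^{\gamma}$, indexed by some lexicographically ordered $\mathbb{Z}^s$, such that
$[L^\gamma,L^{\gamma'}]\subseteq L^{\gamma+\gamma'}$ and such that, for every homogeneous
$a\neq0$, there is a largest $\gamma$ with $a\in L^\gamma$. The class of $a$ in the
corresponding component of the multigraded Lie algebra $\gr(L)$ is its \emph{initial form}
$\ini(a)$. If $[\ini(a),\ini(b)]$ is not zero, it equals $\ini([a,b])$.

Let $r\in L$ be homogeneous and let $I$ be the ideal that it generates. We say that $r$ is
\emph{inert} if $I$ is a free Lie algebra and $I/[I,I]$ is a free $U(L/I)$-module with basis
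$r$. Equivalently, if the classes of the homogeneous elements $e_1,e_2,\dotsc$ form a basis of
$L/I$, then $I$ is freely generated by
\begin{equation}\label{eq:inert}
r\cdot e_{i_1}\dotsm e_{i_n},\qquad n\geq0,\quad i_1\leq\dotsb\leq i_n.
\end{equation}
Inertness is not affected by extension of scalars.

\begin{lem}\label{lem:lift}
Let $L$ be a graded Lie algebra with a filtration and let $r\in L$ be homogeneous. Let $I$ and
$I_0$ be the ideals of $L$ and $\gr(L)$ generated by $r$ and $\ini(r)$. If $\ini(r)$ is inert,
then $r$ is inert and $\gr(L/I)=\gr(L)/I_0$.
\end{lem}

\begin{proof}
Choose homogeneous $e_i\in L$ whose initial forms give a basis of $\gr(L)/I_0$. The initial
forms of the elements \eqref{eq:inert} freely generate $I_0$. Hence these elements freely
generate a subalgebra $\fr\subseteq I$ with $\gr(\fr)=I_0$, and the $e_i$ form a basis of a
complement of $\fr$. By PBW, $I=r\cdot U(L)\subseteq\fr$. Thus $I=\fr$.
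\end{proof}


\section{Generalities on admissible Lie algebras}\label{sec:admissible}

\begin{defi}
A graded Lie algebra $L$ is \emph{admissible} if it has a filtration such that
$\gr(L)=P\ltimes\LL(M)$, where $P$ is a multigraded Lie algebra, $M$ is a multigraded
$P$-module, the last coordinate of the multigrading is the length (which is zero on $P$), and
the following two conditions hold.
\begin{enumerate}
\item[(A.1)] The $P$-module $M\otimes M$ is torsion-free.
\item[(A.2)] If $\alpha,\beta\in L$ are homogeneous and $\ini(\alpha),\ini(\beta)$ are linearly
independent elements of $P$, then there are nonzero Lie monomials in $\alpha,\beta$ of
arbitrarily large degree whose initial forms lie in $M$.
\end{enumerate}
\end{defi}

The free Lie algebra on two generators of degree one is admissible, with $P=0$. Notice that in
an admissible Lie algebra every initial form lies either in $P$ or in $\LL(M)$.

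\begin{lem}\label{lem:pairs}
Let $L$ be admissible and let $\alpha,\beta\in L$ be homogeneous.
\begin{enumerate}[\rm(1)]
\item If $\ini(\alpha),\ini(\beta)$ are linearly independent, then there are two Lie monomials
in $\alpha,\beta$ whose initial forms freely generate a subalgebra of $\LL(M)$.
\item If $\alpha,\beta$ are linearly independent, then $[\alpha,\beta]\neq0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) It suffices to find monomials with linearly independent initial forms in $\LL(M)$. If
$\ini(\alpha),\ini(\beta)\in\LL(M)$ there is nothing to do, and if both lie in $P$ we use (A.2).
Suppose that $\ini(\alpha)\in\LL(M)$ and $\ini(\beta)\in P$. By (A.1) and
Lemma~\ref{lem:tf}(1), $\LL(M)\otimes\LL(M)$ is torsion-free over $P$. Hence
$[\ini(\alpha),\ini(\beta)]\neq0$, and we take $\alpha$ and $[\alpha,\beta]$.

(2) If the initial forms are proportional, subtracting a suitable multiple of $\alpha$ from
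$\beta$ makes them independent. Now apply (1).
\end{proof}

The next lemma is our way of producing admissible filtrations.

\begin{lem}\label{lem:refine}
Let $L$ be a graded Lie algebra with a filtration such that $\gr(L)=P\ltimes N$. Here $N$ is
the quotient of $\LL(M)$ by a multigraded $P$-stable ideal contained in $[\LL(M),\LL(M)]$, and
the last coordinate of the multigrading is the length. Assume {\rm(A.2)}. Let $B$ be a
multigraded $P$-stable ideal of $N$, and set $Q=N/B$, $P'=P\ltimes Q$, $X=X(N,B)$. Suppose
that:
\begin{enumerate}[\rm(a)]
\item $B$ is a free Lie algebra;
\item every homogeneous element of $Q$ is ad-nilpotent on $Q$;
\item the $P'$-module $X\otimes X$ is torsion-free;
\item $H_1(\ft,X)=0$ for every two-dimensional abelian multigraded subalgebra $\ft$ of $Q$.
\end{enumerate}
Refine the filtration of $L$, adding one coordinate, by means of the chain formed by $\gr(L)$
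and the lower central series of $B$. The new filtration makes $L$ admissible, with graded Lie
algebra $P'\ltimes\LL(M')$, where $M'=B/[B,B]$.
\end{lem}

\begin{proof}
The new graded Lie algebra is as stated by (a). Since $M'$ embeds in $X$, (c) gives (A.1). By
(c), nonzero elements of $P'$ act injectively on $X$.

To prove (A.2), let $\alpha,\beta\in L$ have old initial forms $a,b$ that are linearly
independent modulo $B$. We must find Lie monomials in $\alpha,\beta$ of arbitrarily large degree
whose old initial forms lie in $B\setminus[B,B]$.

\underline{Case 1:} $a,b\in N$. By (b) there is a largest $j\geq0$ with $a\cdot b^j\notin B$.
This element and $b$ are independent modulo $B$, by their degrees if $j>0$. Replacing $a$ by
it, we may assume that $c=[a,b]\in B$. The classes of $a,b$ then span a subalgebra $\ft$ as in
(d). If $dc=da\cdot b-db\cdot a$ were zero, then (d) and the Koszul complex of $\ft$ would give
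$m\in X$ of degree zero with $da=ma$. This is impossible, because $da\neq0$ and $X$ lives in
positive degrees. Therefore $d(c\cdot b^j)=dc\cdot b^j\neq0$, and
$c\cdot b^j\in B\setminus[B,B]$ for all $j$.

\underline{Case 2:} $a\in N$ and $b\in P$. For all $j$ we have
$d(a\cdot b^j)=da\cdot b^j\neq0$. If $a\cdot b\in B$, then $a\cdot b^j\in B\setminus[B,B]$ for
all $j\geq1$. Otherwise Case~1 applies to $a$ and $a\cdot b$.

\underline{Case 3:} $a,b\in P$. By hypothesis there are monomials of arbitrarily large degree
with old initial forms in $M$. None of these forms lies in $[B,B]$. So either we are done, or
two of them, of different degrees, lie outside $B$. In the latter event Case~1 applies to those
two monomials.
\end{proof}

\begin{lem}\label{lem:letters}
Let $L$ be admissible, let $\alpha,\beta\in L$ be nonzero homogeneous elements of different
degrees, and let $\nu\geq0$. There are five Lie monomials in $\alpha,\beta$, of the same
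bidegree in $\alpha,\beta$ and of degree $n>\nu$, and an admissible filtration of $L$ with the
following property. The initial forms of the five monomials are linearly independent elements
of $M$ of the same multidegree, and $M$ vanishes in degrees less than $n$.
\end{lem}

\begin{proof}
Start with any admissible filtration and take two monomials as in Lemma~\ref{lem:pairs}(1).
Choose five linearly independent Lie monomials in these two, all of the same large bidegree, and
let $n>\nu$ be their degree. We apply Lemma~\ref{lem:refine} to $N=\LL(M)$ and to its ideal $B$
spanned by the elements of degree at least $n$. Conditions (a) and (b) are clear. By
\eqref{eq:Xfree}, $X$ is free over $U(Q)$, which gives (d). By \eqref{eq:tensor},
$X\otimes X\cong\Ind_P^{P'}(M\otimes M\otimes U(Q))$, so (c) follows from Lemma~\ref{lem:tf}.
Since $[B,B]$ vanishes in degree $n$, the refined filtration is as required.
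\end{proof}


\section{Imposing a relation on a Lie algebra}\label{sec:Lie}

In the first two subsections, $P\ltimes\LL(M)$ is a multigraded Lie algebra as in
Section~\ref{sec:admissible}, and $M\otimes M$ is torsion-free over $P$.

\subsection{An auxiliary module}

We need a quotient of $\LL(M)$ in which homogeneous elements are ad-nilpotent, but which
acquires free subalgebras when the field is extended. It comes from a module in which relations
are imposed only at prescribed positions of the tensor powers of $M$. A device of this sort is
used for nil algebras in \cite{LenaganSmoktunowicz}.

\begin{lem}\label{lem:windows}
There is a multigraded $P$-stable right ideal $\cJ$ of $T(M)$, which vanishes in lengths less
than five, such that $Y=T(M)/\cJ$ has the following properties.
\begin{enumerate}[\rm(1)]
\item Every homogeneous element of $\LL(M)$ acts nilpotently on $Y$ by right multiplication.
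\item Let $\Omega'$ be an extension of $\Omega$, and let $Z$ be a graded
$P_{\Omega'}$-submodule of $M^{\otimes3}_{\Omega'}$ with $Z\cap M^{\otimes3}=0$. Then the
natural map $T(Z)\rightarrow Y_{\Omega'}$ is injective.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\Omega$ is countable, we can list the nonzero homogeneous elements of $\LL(M)$ as
$b_1,b_2,\dotsc$ Let $\ell_i$ be the length of $b_i$ and fix an irrational number $\theta$. We
are going to choose closed arcs $\Gamma_i\subseteq\mathbb{R}/\mathbb{Z}$ of positive length. A
\emph{window of index $i$} is a set of positions $W=\{s+1,\dotsc,s+5\ell_i\}$ with $s\geq0$ and
$s\theta\in\Gamma_i$. Each position $n$ of such a window satisfies
$$n\theta\in\Delta_i=\bigcup_{j=1}^{5\ell_i}(\Gamma_i+j\theta).$$
We require that:
\begin{enumerate}[(i)]
\item $\Delta_i$ has measure at most $2^{-i}/6$, and different windows of index $i$ are
disjoint;
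\item the first position and the last five positions of a window of index $i$ belong to no
window of smaller index.
\end{enumerate}
The arcs can be chosen inductively. Indeed, (ii) holds if $\Gamma_i$ avoids at most six
translates of $\Delta_1\cup\dotsb\cup\Delta_{i-1}$, whose union is a closed set of measure less
than one, and (i) holds if $\Gamma_i$ is short enough.

For a window $W=\{s+1,\dotsc,s+5\ell_i\}\subseteq\{1,\dotsc,n\}$ of index $i$, set
$$\cJ_W=M^{\otimes s}\otimes\bigl(b_i^5\cdot U(P)\bigr)\otimes M^{\otimes(n-s-5\ell_i)}
\subseteq M^{\otimes n}.$$
Let $\cJ$ be the sum of all these spaces, for all $n$. It is a multigraded $P$-stable right
ideal.

(1) The orbits of the rotation by $\ell_i\theta$ are dense. By compactness there is $j_0$ such
that, for every $n\geq0$, we have $(n+j\ell_i)\theta\in\Gamma_i$ for some $0\leq j\leq j_0$.
Hence $Yb_i^{j_0+5}=0$.

(2) We omit the subscript $\Omega'$. We show, by induction on a set $\mathcal{W}$ of windows
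contained in $\{1,\dotsc,3n\}$, that $Z^{\otimes n}\cap\sum_{W\in\mathcal{W}}\cJ_W=0$. Choose
$W\in\mathcal{W}$ of largest index $i$, and let $\cJ'$ be the sum over the other windows of
$\mathcal{W}$. By (i) and (ii), each of these is disjoint from $W$, or is contained in $W$ and
misses its last five positions. Thus
$$M^{\otimes3n}/\cJ'=V'\otimes(V\otimes M^{\otimes5})\otimes V'',$$
where $V',V,V''$ are $P$-modules defined over $\Omega$ and the middle factor corresponds to
$W$. The image of $\cJ_W$ is $V'\otimes aU(P)\otimes V''$, where $a$ is the image of $b_i^5$ in
$V\otimes M^{\otimes5}$.

The last five positions of $W$ contain a block $\{3j+1,3j+2,3j+3\}$. Let $\pi$ be the map that
reduces the corresponding factor $M^{\otimes3}$ modulo $Z$. It kills the image of
$Z^{\otimes n}$. On the other hand, $\pi$ is injective on $aU(P)$. Indeed, if $a\neq0$, then
$\pi(a)\neq0$, because $a$ is defined over $\Omega$ and no nonzero vector of $Z$ is. Moreover
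$\pi(a)$ lies in a tensor product that still has two factors $M$, and this module is
torsion-free by Lemma~\ref{lem:tf}. It follows that
$Z^{\otimes n}\cap(\cJ'+\cJ_W)\subseteq\cJ'$, and the induction is complete.
\end{proof}

\subsection{The relation}

Let $\widetilde B$ be the annihilator of $Y$ in $\LL(M)$. It is a multigraded $P$-stable ideal
that vanishes in lengths less than five. Set $Q=\LL(M)/\widetilde B$ and $P'=P\ltimes Q$. We
identify the elements of $\LL(M)$ of length at most four with their images in $Q$. By
Lemma~\ref{lem:windows}(1), homogeneous elements of $Q$ are ad-nilpotent on $Q$.

Suppose that $u_1,u_2,u_3,u_4,v\in M$ are linearly independent, have the same multidegree, and
have the least degree that occurs in $M$. Fix $t\geq1$ so large that
$$g=u_2\cdot u_1^t+u_4\cdot u_3^t$$
lies in $\widetilde B$, and define
\begin{equation}\label{eq:relator}
w_i=[[u_i,v],v],\qquad r=\sum_{i=1}^4\,[[g,u_i],w_i]\in\widetilde B.
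\end{equation}
Let $I$ be the ideal of $P\ltimes\LL(M)$ generated by $r$.

\begin{prop}\label{prop:relator}
The element $r$ is inert in $P\ltimes\LL(M)$. Moreover, $N=\LL(M)/I$ and $B=\widetilde B/I$
satisfy conditions {\rm(a)--(d)} of Lemma~\ref{lem:refine}.
\end{prop}

\begin{proof}
We already know (b). Write $\cU=U(P')$ and
$\cX=X(\LL(M),\widetilde B)=M\otimes_{U(P)}\cU$. Since $g\in\widetilde B$,
$$dr=dg\cdot\sum_{i}u_iw_i\in\cX,\qquad\text{and}\qquad X=X(N,B)=\cX/dr\,\cU.$$

\underline{Step 1:} Twisting by characters.

Let $u_i^*\colon M\rightarrow\Omega$ be linear maps with $u_i^*(u_j)=\delta_{ij}$ that vanish
on $v$ and in all higher degrees. They vanish on $M\cdot P$. Let
$C=\Omega[\chi_1,\dotsc,\chi_4]$ be a polynomial ring. Extend $\sum\chi_iu_i^*$ to a linear map
$\chi\colon P'\rightarrow C$ that is zero on $P$ and on $[Q,Q]$. Then $\chi([P',P'])=0$, so
$b\mapsto b+\chi(b)$, for $b\in P'$, defines a $C$-algebra automorphism $\tau$ of
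$\cU\otimes C$. It fixes $U(P)$, and hence induces a semilinear automorphism $\tau$ of
$\cX\otimes C$.

From the formula for $d[a,b]$, the term of $\tau(dg)$ of highest degree in the $\chi_i$ is
$\xi\otimes1$, where
$$\xi=\chi_1^{t-1}(\chi_1u_2-\chi_2u_1)+\chi_3^{t-1}(\chi_3u_4-\chi_4u_3)\in M\otimes C.$$
Therefore, with $z=\sum_i\chi_iw_i$,
\begin{equation}\label{eq:top}
\tau(dr)=\xi\otimes z+\text{terms of lower degree in the }\chi_i.
\end{equation}

\underline{Step 2:} Specializing the characters.

Applying $u_j^*$ to the first tensor factor is a $P$-linear map
$M^{\otimes3}\rightarrow M\otimes M$ that sends $w_i$ to $\delta_{ij}\,v\otimes v$. As
$M\otimes M$ is torsion-free, $w_1,\dotsc,w_4$ are a basis of a free $U(P)$-module.

Let $\fp$ be a prime ideal of $C$ of height at most one, and let $\Omega'$ be a field
containing $C/\fp$. Let $\lambda\in(\Omega')^4$ be the image of $(\chi_1,\dotsc,\chi_4)$, and let
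$\xi_\lambda,z_\lambda$ be the images of $\xi,z$. For the moment we work over $\Omega'$. The
field $\Omega(\lambda)$ has transcendence degree at least three over $\Omega$. Hence
$(\lambda_1,\lambda_3)\neq(0,0)$, so that $\xi_\lambda\neq0$, and $\lambda$ is not a multiple of a
vector of $\Omega^4$. Consequently $Z_\lambda=z_\lambda U(P)$ is free of rank one and contains
no nonzero vector defined over $\Omega$. By Lemma~\ref{lem:windows}(2), $Z_\lambda$ generates a
free subalgebra $Q_\lambda=\LL(Z_\lambda)$ of $Q$, and no nonzero element of $Q_\lambda$ acts
nilpotently on $Y$.

Let $E_\lambda=P\ltimes Q_\lambda$. Then
$$\Ind_P^{E_\lambda}M=M\oplus\bigl(M\otimes Z_\lambda\otimes T(Z_\lambda)\bigr).$$
The $P$-module $M\otimes Z_\lambda$ is free, and $\xi_\lambda\otimes z_\lambda$ is part of a
basis. The $E_\lambda$-submodule generated by this element is
$(\xi_\lambda\otimes z_\lambda)U(P)\otimes T(Z_\lambda)$. We obtain an exact sequence
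\begin{equation}\label{eq:exact}
0\longrightarrow U(E_\lambda)\xrightarrow{\ \xi_\lambda\otimes z_\lambda\ }
\Ind_P^{E_\lambda}M\longrightarrow G_\lambda\longrightarrow0,
\end{equation}
in which $G_\lambda$, as a $P$-module, is the direct sum of $M$ and a free module.

Now let $V$ be a left $\cU$-module, defined over $\Omega$, such that $V_{\Omega'}$ is free over
$U(E_\lambda)$. Tensoring \eqref{eq:exact} with $V_{\Omega'}$, we see that
\begin{equation}\label{eq:injective}
V\otimes C/\fp\longrightarrow(M\otimes_{U(P)}V)\otimes C/\fp,\quad
y\longmapsto\xi\otimes zy,\quad\text{is injective.}
\end{equation}
By PBW this applies to $V=\cU$, for every $\fp$ as above.

\underline{Step 3:} The element $r$ is inert, and (a) holds.

By \eqref{eq:top} and \eqref{eq:injective}, with $V=\cU$ and $\fp=0$, the annihilator of
$\tau(dr)$ in $\cU\otimes C$ is zero. Hence so is the annihilator of $dr$ in $\cU$. Lift a
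homogeneous basis of $P'$ to $P\ltimes\LL(M)$, and let $q$ run through the ordered monomials in
the lifts. The elements $r\cdot q$ generate $I$ as an ideal of $\widetilde B$, and we have just
shown that they are linearly independent modulo $[\widetilde B,\widetilde B]$. So they are part
of a set of free generators of $\widetilde B$, and $B$ is free on the remaining ones. By the
elimination theorem, $I$ is freely generated by the elements $r\cdot qq'$, where $q'$ is a word
in the remaining generators. The products $qq'$ give a basis of $U(P\ltimes N)$. Thus $r$ is
inert.

\underline{Step 4:} Condition (d) holds.

Let $\ft$ be as in (d) and let $V=\cU/\cU\ft$. The sequence
$0\rightarrow\cU\rightarrow\cX\rightarrow X\rightarrow0$ is exact, and $\cX$ is free over
$U(\ft)$. Hence $H_1(\ft,X)$ is the kernel of the map $V\rightarrow M\otimes_{U(P)}V$ given by
multiplication by $dr$.

Independent elements of $M$ do not commute in $Q$. So at most one element of a homogeneous
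basis of $\ft$ lies in $M$, and $\fp=\chi(\ft)C$ is a prime ideal of height at most one. We use
Step~2 for this $\fp$. Every element of $\ft_{\Omega'}$ acts nilpotently on $Y_{\Omega'}$,
being a sum of two commuting nilpotent operators. Therefore
$\ft_{\Omega'}\cap E_\lambda=\ft_{\Omega'}\cap Q_\lambda=0$. By PBW, $V_{\Omega'}$ is free over
$U(E_\lambda)$, and \eqref{eq:injective} holds. By \eqref{eq:top}, and because $C/\fp$ is
graded, multiplication by $\tau(dr)$ is injective on $V\otimes C/\fp$. Finally, $\tau$ fixes
$\ft$ modulo $\fp$, so it induces bijections of the source and the target of this map. It
follows that multiplication by $dr$ is injective as well.

\underline{Step 5:} Condition (c) holds.

Let $\Omega'$ be the field of fractions of $C\otimes C$, and let $\lambda,\mu\in(\Omega')^4$ be
the points given by the two embeddings of $C$. We work first over $\Omega'$. Set
$X_\lambda=\Ind_{E_\lambda}^{P'}G_\lambda$ and $X_\mu=\Ind_{E_\mu}^{P'}G_\mu$. We claim that
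$X_\lambda\otimes X_\mu$ is a torsion-free $P'$-module.

The eight coordinates of $\lambda,\mu$ are algebraically independent over $\Omega$. Hence
$\lambda,\mu$ span a plane that contains no nonzero vector of $\Omega^4$. So the sum
$Z_\lambda+Z_\mu$ is direct and contains no nonzero vector defined over $\Omega$. By
Lemma~\ref{lem:windows}(2), $\LL(Z_\lambda\oplus Z_\mu)$ embeds in $Q$, and thus
$Q_\lambda\cap Q_\mu=0$.

Let $U_j(Q)$ be the PBW filtration of $U(Q)$. The module
$X_\mu=G_\mu\otimes_{U(Q_\mu)}U(Q)$ is the ascending union of the $E_\lambda$-submodules
$G_\mu U_j(Q)U(Q_\lambda)$. Apply PBW to an ordered basis of $Q$ that begins with a basis of
$Q_\mu$ and ends with a basis of $Q_\lambda$. It shows that the successive quotients are
$$\Ind_P^{E_\lambda}(G_\mu\otimes\Sigma_j),\qquad\text{where }
\Sigma_j=\Sym^j\bigl(Q/(Q_\lambda+Q_\mu)\bigr).$$
By two applications of \eqref{eq:tensor}, $X_\lambda\otimes X_\mu$ is an ascending union of
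submodules with successive quotients $\Ind_P^{P'}(G_\lambda\otimes G_\mu\otimes\Sigma_j)$. By
Step~2, the $P$-module $G_\lambda\otimes G_\mu$ is the direct sum of $M\otimes M$ and a free
module. The claim now follows from Lemma~\ref{lem:tf}.

We return to $\Omega$ and consider
$$X^0=(\cX\otimes C)/(\xi\otimes z)(\cU\otimes C),\qquad
X^\tau=(\cX\otimes C)/\tau(dr)(\cU\otimes C).$$
The module $X^0$ is torsion-free over $C$. Indeed, suppose that $fm=(\xi\otimes z)q$ with
$f\in C$ irreducible, $m\in\cX\otimes C$ and $q\in\cU\otimes C$. By \eqref{eq:injective} for
$\fp=fC$, the element $q$ is divisible by $f$, and we can cancel $f$. Consequently
$X^0\otimes X^0$ embeds in $X_\lambda\otimes_{\Omega'}X_\mu$. By the claim, it is torsion-free
over $\cU\otimes C\otimes C$.

Filter $X^\tau$ by the degree in the $\chi_i$. The associated graded module is $X^0$, by
\eqref{eq:top} and because $\xi\otimes z$ has zero annihilator. Therefore
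$X^\tau\otimes X^\tau$ is also torsion-free over $\cU\otimes C\otimes C$. Lastly, $\tau$ embeds
$X\otimes X$ in $X^\tau\otimes X^\tau$. This embedding is semilinear with respect to the
injective homomorphism $\cU\rightarrow\cU\otimes C\otimes C$ that sends $b\in P'$ to
$b+\chi(b)\otimes1+1\otimes\chi(b)$. Hence $X\otimes X$ is torsion-free over $\cU$.
\end{proof}

\subsection{Main result on Lie algebras}

\begin{theo}\label{theo:Lie}
Let $L$ be an admissible Lie algebra, let $\alpha,\beta\in L$ be nonzero homogeneous elements
of different degrees, and let $\nu\geq0$. There is a bihomogeneous Lie polynomial $\Lambda$ in
two variables, with integer coefficients, such that $\Lambda(\alpha,\beta)$ is inert of degree
greater than $\nu$, and the quotient of $L$ by the ideal that it generates is admissible.
\end{theo}

\begin{proof}
Take five monomials and a filtration as in Lemma~\ref{lem:letters}, and call their initial
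forms $u_1,\dotsc,u_4,v$. The expression $r$ in \eqref{eq:relator} has integer coefficients and
is homogeneous of length $t+5$. Substituting the five monomials in it gives
$\Lambda(\alpha,\beta)$ with $\Lambda$ bihomogeneous, and $\ini(\Lambda(\alpha,\beta))=r$. By
Proposition~\ref{prop:relator} and Lemma~\ref{lem:lift}, $\Lambda(\alpha,\beta)$ is inert, and
the quotient $L'$ satisfies $\gr(L')=P\ltimes N$. Homogeneous elements of $L'$ with initial
forms in $P$ have lifts to $L$ with the same initial forms, and $M$ embeds in $N$. Hence $L'$
inherits (A.2). By Proposition~\ref{prop:relator} and Lemma~\ref{lem:refine}, $L'$ is
admissible.
\end{proof}


\section{Imposing a relation on a formal deformation}\label{sec:deformations}

\subsection{Stages}

Let $\cV$ be the disjoint union of finite sets of indeterminates $\cV_1,\cV_2,\dotsc$ We write
$$K=k(\cV),\qquad K_n=k(\cV_1\cup\dotsb\cup\cV_n),\qquad K_0=k.$$
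For $f\in K$, let $\deg f$ be the least $n$ with $f\in K_n$. Each $K_n$ is algebraically closed
in $K$. We regard
$$\nabla f=\sum_{e\in\cV}\frac{\partial f}{\partial e}\,e$$
as an element of the graded $K$-vector space with basis $\cV$, and we write $\sigma_n(f)$ for
its component of degree $n$. As $k$ has characteristic zero, the highest nonzero component of
$\nabla f$ has degree $\deg f$ whenever $f\notin k$.

Given an integer $\nu\geq0$, set $F=K_\nu$ and
$S=F[\cV_{\nu+1}\cup\cV_{\nu+2}\cup\dotsb]$. Let $L$ be the graded $F$-vector space with basis
$\cV$, and let
$$S_{(n)}=\{f\in S\cap K_n\colon\sigma_n(f)\in L\},\qquad n\geq1.$$
Thus $S_{(n)}=K_n$ for $n\leq\nu$. For $n>\nu$, the elements of $S_{(n)}$ are the sums of an
$F$-linear combination of $\cV_n$ and an element of $S\cap K_{n-1}$.

Let $A$ be a $k[[\hbar]]$-algebra with $A/\hbar A=S$ and without $\hbar$-torsion. We denote the
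residue of $a\in A$ by $\bar a$. The Lie bracket $\{a,b\}=\hbar^{-1}(ab-ba)$ of $A$ induces a
Poisson bracket on $S$, which extends to $K$. Suppose that
\begin{equation}\label{eq:structure}
\{e,e'\}\in S_{(i+j)}\qquad\text{for all }e\in\cV_i,\ e'\in\cV_j.
\end{equation}
Define a bilinear bracket on $L$ by $[e,e']=\sigma_{i+j}(\{e,e'\})$. For $f\in K_i$ and
$g\in K_j$, with $i,j\geq1$, the coefficients in
$\{f,g\}=\sum\frac{\partial f}{\partial e}\frac{\partial g}{\partial e'}\{e,e'\}$ lie in
$K_{i+j-1}$. Hence
\begin{equation}\label{eq:symbol}
\{f,g\}\in K_{i+j},\qquad\sigma_{i+j}(\{f,g\})=[\sigma_i(f),\sigma_j(g)].
\end{equation}
It follows that $L$ is a graded Lie algebra over $F$ and that
$\{S_{(i)},S_{(j)}\}\subseteq S_{(i+j)}$.

\begin{defi}
A \emph{stage of level $\nu$} consists of the following data.
\begin{enumerate}[(1)]
\item An $\hbar$-adically complete and separated $k[[\hbar]]$-algebra $A$ without
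$\hbar$-torsion, and an identification $A/\hbar A=S$ for which \eqref{eq:structure} holds.
\item A $k$-embedding $F\rightarrow\Omega$ such that $L_\Omega$ is admissible.
\item A $k$-algebra automorphism $\phi$ of $A$ with $\phi(\hbar)=2\hbar$ that induces
$e\mapsto2e$ on all $e\in\cV$.
\end{enumerate}
A \emph{successor} of $A$ is a stage $A'$ of level $\nu'\geq\nu$, with $\cV'_n=\cV_n$ for
$n\leq\nu$, together with a $k[[\hbar]]$-algebra homomorphism $A\rightarrow A'$ that commutes
with $\phi$. We require the induced map $S\rightarrow S'$ to be the identity on $F$ and to send
$S\cap K_n$ into $K'_n$ for every $n$.
\end{defi}

A successor of a successor is a successor. The automorphism $\phi$ will serve only to compute
the center.

There is a \emph{free stage} of level zero. Let $\mathfrak{f}$ be the free Lie $k$-algebra on
$x,y$, and let $A$ be the $\hbar$-adic completion of the subalgebra of $U(\mathfrak{f})[\hbar]$
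generated by $\hbar$ and $\hbar\mathfrak{f}$. By PBW, $A/\hbar A$ is the polynomial ring on the
residues of the elements $\hbar e$, where $e$ runs through a homogeneous basis of
$\mathfrak{f}$ containing $x,y$. Here $L=\mathfrak{f}$, and $\phi$ is induced by the
automorphism of $U(\mathfrak{f})[\hbar]$ that fixes $U(\mathfrak{f})$ and doubles $\hbar$.

The next lemma is the usual microlocalization, compare \cite{AVV}.

\begin{lem}\label{lem:localize}
A stage of level $\nu$ has, for each $\nu'\geq\nu$, a successor of level $\nu'$ with the same
indeterminates and the same Poisson field $K$.
\end{lem}

\begin{proof}
Let $\Sigma$ be the set of nonzero elements of $S\cap K_{\nu'}$. In $A/\hbar^nA$ we have
$(\operatorname{ad}s)^n=0$ for all $s$. Hence $s^na$ is a left multiple of $s$, and $as^n$ is a
right multiple of $s$, for all $a$. So the preimage of $\Sigma$ in $A/\hbar^nA$ is an Ore set,
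and it consists of regular elements because $S$ is a domain. By exactness, the localization has
$\hbar$-adic graded ring $(\Sigma^{-1}S)[\hbar]/(\hbar^n)$. Let $A'$ be the inverse limit of
these localizations. It is complete, separated and without $\hbar$-torsion, its residue ring is
$\Sigma^{-1}S$, and $\phi$ extends to it. The embedding of $F$ in $\Omega$ extends to
$K_{\nu'}$, because $\Omega$ has infinite transcendence degree over $F$. This does not change
$L_\Omega$.
\end{proof}

\begin{prop}\label{prop:quotient}
Let $A$ be a stage of level $\nu$, let $n>\nu$, and let $\rho\in A$ be an eigenvector of $\phi$
with $\bar\rho\in S_{(n)}$. Let $I$ be the ideal of $L$ generated by $r=\sigma_n(\bar\rho)$.
Suppose that $r$ is inert and that $(L/I)_\Omega$ is admissible. Then $A$ has a successor in
which the image of $\rho$ is zero.
\end{prop}

\begin{proof}
Choose $\cV'\subseteq\cV$ whose classes form a basis of $L/I$. It contains
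$\cV_1,\dotsc,\cV_\nu$. Let $e_1,e_2,\dotsc\in A$ be lifts of the elements of $\cV'$, and write
$\delta_a(b)=\{a,b\}$. Let $\fr$ be the Lie $k$-subalgebra of $(A,\{\,,\})$ generated by the
elements
\begin{equation}\label{eq:generators}
\delta_{e_{i_s}}\dotsm\delta_{e_{i_1}}(\rho),\qquad s\geq0,\quad i_1\leq\dotsb\leq i_s.
\end{equation}
Take a basis, formed by Lie monomials, of the free Lie algebra on symbols for these elements.
Its evaluation is a family $\cR$ that spans $\fr$. By \eqref{eq:symbol}, the residue of each
member of $\cR$ lies in the appropriate $S_{(j)}$, with $j\geq n$. Since $r$ is inert, the images
of these residues under the maps $\sigma_j$ form an $F$-basis of $I$. By a triangular change of
variables, $S$ is therefore the polynomial ring in the residues $\overline{\cR}$ over
$$S'=F[\cV'_{\nu+1}\cup\cV'_{\nu+2}\cup\dotsb].$$

Order $\cR$ and fix a $k$-linear lift of $S'$ to $A$. Every element of $A$ has a unique
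expansion $\sum_j\hbar^j\sum_\omega s_{j,\omega}\,\omega$. Here $\omega$ runs through the
ordered monomials in $\cR$, the coefficients $s_{j,\omega}$ lie in the lift of $S'$, and the inner
sums are finite. Let $J$ be the set of elements with $s_{j,1}=0$ for all $j$. It is closed, and
$A/J\cong S'[[\hbar]]$ as a $k[[\hbar]]$-module. Since $ab-ba\in\hbar\fr$ for $a,b\in\fr$, any
nonempty product of elements of $\fr$ is a $k[\hbar]$-linear combination of nonempty ordered
monomials. Hence $J$ is the closure of the left ideal $A\fr$.

We show that $J$ is two-sided. Let $\cD$ be the ring of operators on $A$ generated by the left
multiplications $l_a$ and the operators $\delta_a$, for $a\in A$. They satisfy
$$\delta_{ab}=l_a\delta_b+l_b\delta_a-\hbar\,\delta_b\delta_a,\qquad
[\delta_a,l_b]=l_{\{a,b\}},\qquad[\delta_a,\delta_b]=\delta_{\{a,b\}}.$$
The first identity shows that $\bar a\mapsto\delta_a$ is a $k$-derivation from $S$ to the left
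$S$-module $\cD/\hbar\cD$. As $S$ is a localization of $k[\cV'\cup\overline{\cR}]$, every
$\delta_a$ is, modulo $\hbar\cD$, an $S$-linear combination of the $\delta_{e_i}$ and the
$\delta_b$ with $b\in\cR$. The other two identities allow us to reorder products, by induction
on the number of factors $\delta$. Thus $\cD/\hbar\cD$ is spanned over $S$ by the operators
$$\delta_{b_1}\dotsm\delta_{b_m}\delta_{e_{i_s}}\dotsm\delta_{e_{i_1}},\qquad
b_1,\dotsc,b_m\in\cR,\quad i_1\leq\dotsb\leq i_s.$$
All of them send $\rho$ into $\fr$. So $\cD\rho\subseteq A\fr+\hbar\cD\rho$, and iterating we
get $\cD\rho\subseteq J$. Since also $A\fr\subseteq\cD\rho$, the set $J$ is the closure of
$\cD\rho$. Right multiplication by $a$ is the operator $l_a-\hbar\delta_a\in\cD$, so $J$ is a
two-sided ideal. Moreover $\phi(J)=J$, because $\phi$ normalizes $\cD$ and $\rho$ is an
eigenvector.

Set $A'=A/J$. It is complete, separated and without $\hbar$-torsion, and
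$A'/\hbar A'=S/(\overline{\cR})=S'$. Because the change of variables was triangular, the
projection $S\rightarrow S'$ sends $S\cap K_j$ into $K_j'$ and $S_{(j)}$ into $S'_{(j)}$, and
under $\sigma_j$ it corresponds to the projection $L\rightarrow L/I$. Hence
\eqref{eq:structure} holds for $A'$, with Lie algebra $L/I$, and $A'$ is the required successor.
\end{proof}

\subsection{Leading terms of commutators}

Fix a stage $A$. Every nonzero $a\in A$ can be written as $\hbar^jf$ with $\bar f\neq0$. We call
$\bar f$ the \emph{leading coefficient} of $a$. For units we write $(a,b)=a^{-1}b^{-1}ab$. For
results related to the next lemma in free Poisson fields, see \cite{MakarShestakov}.

\begin{lem}\label{lem:Poisson}
If $f,g\in K$ are algebraically independent over $k$, then
$\deg\{f,g\}>\max(\deg f,\deg g)$. In particular, $\{f,g\}\neq0$.
\end{lem}

\begin{proof}
The vectors $\nabla f,\nabla g\in L_K$ are linearly independent. After subtracting a multiple of
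one from the other, if necessary, their highest components $\alpha,\beta$ are linearly
independent. Let $i,j\geq1$ be the degrees of $\alpha,\beta$, so that
$\max(i,j)=\max(\deg f,\deg g)$. Order $\cV$ and write
$\nabla f\wedge\nabla g=\sum_{e<e'}c_{ee'}\,e\wedge e'$. The highest component of this bivector
is $\alpha\wedge\beta$, and all $c_{ee'}$ lie in $K_{i+j-1}$. Since
$\{f,g\}=\sum_{e<e'}c_{ee'}\{e,e'\}$, we get $\sigma_{i+j}(\{f,g\})=[\alpha,\beta]$. The
coefficients of $\alpha,\beta$ lie in a finitely generated extension of $F$, which embeds in
$\Omega$ over $F$. Hence $[\alpha,\beta]\neq0$ by Lemma~\ref{lem:pairs}(2).
\end{proof}

\begin{lem}\label{lem:commutator}
Let $f,b\in A$ with $\bar f\notin k$ and $fb\neq bf$. Then the leading coefficient of $fb-bf$ is
transcendental over $k(\bar f)$.
\end{lem}

\begin{proof}
Suppose that the statement fails for $f$. Choose $b$ such that $fb-bf=\hbar^jg$, with
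$\bar g\neq0$ algebraic over $k(\bar f)$, and with $j$ as small as possible. Note that $j\geq1$.
The bracket $\{\bar f,\bar b\}$ equals $\bar g$ or $0$, so its degree is at most $\deg\bar f$.
By Lemma~\ref{lem:Poisson}, $\bar b$ is algebraic over $k(\bar f)$. By separability, there are
polynomials $p_i$ over $k$ with
$$\sum_ip_i(\bar f)\bar b^i=0,\qquad c=\sum_ii\,p_i(\bar f)\bar b^{i-1}\neq0.$$
Write $\sum_ip_i(f)b^i=\hbar b'$. Then $fb'-b'f=\hbar^{j-1}g'$, where $\bar g'=c\bar g$ is
nonzero and algebraic over $k(\bar f)$. This contradicts the choice of $j$.
\end{proof}

\begin{lem}\label{lem:units}
Let $a,b$ be units of $A$ that do not commute. Set $c_1=(a,b)$ and $c_2=(a,c_1)$. Then
$c_i=1+\hbar^{j_i}f_i$ with $j_i\geq1$ and $1\leq\deg\bar f_1<\deg\bar f_2$.
\end{lem}

\begin{proof}
As $a\notin k[[\hbar]]$, we can write $a=a_0+\hbar^jf$ with $j\geq0$, $a_0\in k[\hbar]$ and
$\bar f\notin k$. Then $\bar a\in k[\bar f]$. Let $g$ be the leading coefficient of $fb-bf$.
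From $c_1-1=a^{-1}b^{-1}(ab-ba)$ we get $\bar f_1=g/(\bar a\bar b)$.

This element is transcendental over $k(\bar f)$. If $\bar b$ is algebraic over $k(\bar f)$, this
follows from Lemma~\ref{lem:commutator}. Otherwise, by Lemma~\ref{lem:Poisson},
$g=\{\bar f,\bar b\}$ has larger degree than $\bar f$ and $\bar b$, and then so does $\bar f_1$.

By Lemma~\ref{lem:Poisson} again, $\{\bar f,\bar f_1\}$ has larger degree than $\bar f$ and
$\bar f_1$. Since $c_2-1=\hbar^{j+j_1}a^{-1}c_1^{-1}(ff_1-f_1f)$, we obtain
$\bar f_2=\{\bar f,\bar f_1\}/\bar a$, and the result follows.
\end{proof}

\subsection{Main result on deformations}

Nilpotent groups satisfy nontrivial semigroup identities, as shown by Mal'cev and by Neumann and
Taylor \cite{NeumannTaylor}. Consequently their subsemigroups satisfy the Ore condition. We use
this in the following form: in a nilpotent group generated by $a$ and $b$, every element can be
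written as $p(a,b)q(a,b)^{-1}$ with semigroup words $p,q$.

\begin{theo}\label{theo:step}
Let $a,b$ be units of a stage $A$ that are eigenvectors of $\phi$. There are different semigroup
words $p,q$, with the same number of occurrences of each letter, and a successor of $A$ in which
$p(a,b)=q(a,b)$.
\end{theo}

\begin{proof}
If $ab=ba$ there is nothing to prove. Otherwise, let $c_i=1+\hbar^{j_i}f_i$ be as in
Lemma~\ref{lem:units}, and let $n_i=\deg\bar f_i$. By Lemma~\ref{lem:localize} we may assume
that the level $\nu$ is at least $n_2$. Then $\bar f_i\in S_{(n_i)}$, and
$\alpha=\sigma_{n_1}(\bar f_1)$ and $\beta=\sigma_{n_2}(\bar f_2)$ are nonzero elements of $L$
of different degrees. Let $\Lambda$ be given by Theorem~\ref{theo:Lie} for $L_\Omega$, let
$(d_1,d_2)$ be its bidegree, and let $n=d_1n_1+d_2n_2>\nu$.

For $i,j\geq1$ we have
$$(1+\hbar^if,\,1+\hbar^jg)\equiv1+\hbar^{i+j+1}\{f,g\}\pmod{\hbar^{i+j+2}}.$$
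In $\Lambda$, replace brackets by group commutators, integer multiples by powers, and sums by
products. Evaluating the resulting word at $c_1,c_2$ gives an element congruent to
$1+\hbar^m\Lambda(f_1,f_2)$ modulo $\hbar^{m+1}$, where $m=d_1(j_1+1)+d_2(j_2+1)-1$ and
$\Lambda$ is computed with $\{\,,\}$. This element has the form $w(a,b)$, where $w$ lies in the
commutator subgroup of the free group $\Phi$ of rank two.

The $s$-th term of the lower central series of the group of units of $A$ lies in
$1+\hbar^{s-1}A$. Choose semigroup words $p,q$ with $w\equiv pq^{-1}$ modulo the $(m+2)$-th term
of the lower central series of $\Phi$. They have the same number of occurrences of each letter,
and
$$p(a,b)q(a,b)^{-1}=1+\hbar^m\rho,\qquad\bar\rho=\Lambda(\bar f_1,\bar f_2).$$
The left hand side is fixed by $\phi$, so $\rho$ is an eigenvector. By \eqref{eq:symbol},
$\bar\rho\in S_{(n)}$ and $\sigma_n(\bar\rho)=\Lambda(\alpha,\beta)$. In particular $\rho\neq0$,
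and thus $p\neq q$. Proposition~\ref{prop:quotient} provides a successor in which $\rho=0$.
\end{proof}


\section{Division rings without free subsemigroups}\label{sec:division}

\begin{theo}\label{theo:main}
Let $k$ be a countable field of characteristic zero. There exists a noncommutative division
ring $D$ with the following four properties.
\begin{enumerate}[\rm(1)]
\item For all $a,b\in D$ there are different semigroup words $p,q$ in two letters such that
$p(a,b)=q(a,b)$.
\item The center of $D$ is $k$, every element of $D\setminus k$ is transcendental over $k$,
and $D$ is generated by two elements as a division $k$-algebra.
\item There is a surjective valuation $\upsilon\colon D\rightarrow\mathbb{Z}\cup\{\infty\}$,
trivial on $k$, such that $\gr_\upsilon(D)$ is commutative.
\item Every ordering of $k$ extends to an ordering of $D$.
\end{enumerate}
\end{theo}

\begin{proof}
\underline{Step 1:} A sequence of stages.

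We construct stages $A_0\rightarrow A_1\rightarrow\dotsb$, where $A_0$ is the free stage and
$A_{m+1}$ is a successor of $A_m$ of larger level. The ring $A_m[\hbar^{-1}]$ contains the
images of $x$ and $y$. Let $R_m$ be its smallest $k$-subalgebra that contains them and that
contains the inverse of each of its elements that is invertible in $A_m[\hbar^{-1}]$. Then $R_m$
is countable, it is fixed pointwise by $\phi$, and it maps to $R_{m+1}$.

Since $A_m/\hbar A_m$ is a domain, a unit of $R_m$ has the form $\hbar^ja$, where $a$ is a unit
of $A_m$ and an eigenvector of $\phi$. The relation in Theorem~\ref{theo:step} is not affected
when its two arguments are multiplied by powers of $\hbar$. So, by that theorem and
Lemma~\ref{lem:localize}, we can choose $A_{m+1}$ in such a way that a prescribed pair of units of
$R_m$ satisfies a nontrivial semigroup relation in $R_{m+1}$.

Fix a surjection $m\mapsto(i_m,j_m)$ from $\mathbb{N}$ onto $\mathbb{N}^2$ with $i_m\leq m$. As
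soon as $A_i$ has been constructed, we enumerate the pairs of units of $R_i$. In passing from
$A_m$ to $A_{m+1}$, we treat the image of the $j_m$-th pair of $R_{i_m}$. In this way every
pair of units of every $R_i$ is eventually treated.

\underline{Step 2:} The division ring.

Let $A_\infty=\varinjlim A_m$. It has no $\hbar$-torsion. Let $F_m$ be the field $F$ of the stage
$A_m$. Passing to a successor does not increase the degree of a residue, and the levels tend to
infinity. Hence
$$A_\infty/\hbar A_\infty=\bigcup_mF_m=F_\infty,$$
a purely transcendental extension of $k$. The residues $x_0,y_0$ of $\hbar x,\hbar y$ are two of
its indeterminates. By the completeness of the $A_m$, every element of $A_\infty$ with nonzero
residue is a unit. Let $O=A_\infty/\bigcap_n\hbar^nA_\infty$. It has no $\hbar$-torsion, and
each of its nonzero elements is a power of $\hbar$ times a unit. Therefore $O[\hbar^{-1}]$ is a
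division ring. It carries the $\hbar$-adic valuation $\upsilon$, with graded ring
$F_\infty[\hbar,\hbar^{-1}]$, and the automorphism $\phi$.

Let $D$ be the union of the images of the $R_m$ in $O[\hbar^{-1}]$. An element of $R_m$ with
nonzero image is a power of $\hbar$ times a unit at some later stage $A_{m'}$, so it becomes a
unit of $R_{m'}$. Thus $D$ is a division ring, generated over $k$ by $x$ and $y$, and any two of
its nonzero elements come from a pair of units of some $R_m$. Now (1) follows from Step~1.
Since $\upsilon(x)=-1$, (3) holds as well.

\underline{Step 3:} The center and the orderings.

Algebraically independent elements of $F_\infty$ have a nonzero Poisson bracket, by
Lemma~\ref{lem:Poisson} applied at all sufficiently late stages. In particular
$\{x_0,y_0\}\neq0$, and $D$ is not commutative.

Let $z\neq0$ be central in $D$, and write $z=\hbar^ju$ with $u$ a unit of $O$. Then
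$\{\bar u,x_0\}=\{\bar u,y_0\}=0$. So $\bar u$ is algebraic over both $k(x_0)$ and $k(y_0)$,
which forces $\bar u\in k$. From $\phi(z)=z$ we get $2^j\bar u=\bar u$, that is, $j=0$. Thus all
nonzero central elements have value zero. As $z-\bar u$ is central and has positive value,
$z=\bar u\in k$.

Similarly, a nonzero element $z$ that is algebraic over $k$ has value zero, and its residue
$\bar z$ lies in $k$. Then $z-\bar z$ is algebraic and has positive value, so $z\in k$. This
proves (2).

Finally, an ordering of $k$ extends to the purely transcendental extension $F_\infty$. Declaring
$\hbar^ju$ to be positive when $\bar u$ is positive gives an ordering of $O[\hbar^{-1}]$, and
hence of $D$. This proves (4).
\end{proof}

Free generators of a free group or of a free algebra generate a free semigroup. By (1) and (2),
the division ring $D$ is therefore a counterexample to each of (G), (S), (A) and (GA). Since (1)
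passes to subrings, every noncommutative division subring of $D$ also violates (G), and every
noncommutative subring violates (S).

\begin{coro}
A field of characteristic zero is the center of a noncommutative division ring without
noncyclic free subgroups if, and only if, it is countable.
\end{coro}

\begin{proof}
One implication is Theorem~\ref{theo:main}. The other is Chiba's theorem \cite{Chiba} that a
noncommutative division ring with uncountable center has a noncyclic free subgroup.
\end{proof}

\begin{rem}
Characteristic zero is essential to the proofs of Lemmas~\ref{lem:Poisson} and
\ref{lem:commutator}, because in characteristic $p$ all $p$-th powers are Poisson central.
Whether (G) holds in positive characteristic is not decided by our arguments.
\end{rem}


\end{document}
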